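\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\P{\mathbb P}
\def\A{\mathbb A}
\def\O{\mathcal O}
\def\cE{\mathcal E}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Rank-2 bundles on hypersurfaces in $\P^6$]{Rank-2 vector bundles on hypersurfaces of every degree in $\P^6$ and the geometry of Hankel determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every characteristic and for every $d\ge2$, we construct smooth hypersurfaces of degree $d$ in $\P^6$ that carry a stable rank-2 bundle, with $c_1=-h$ and $c_2=(d-1)h^2$. For $d=2$ this is the Cayley bundle. For $d=3$ the cubic fivefolds obtained have codimension 3 in moduli, and the bundle is not a pullback of the Cayley bundle. The same construction gives stable rank-3 bundles on smooth hypersurfaces of every degree in $\P^7$, and shows that on certain smooth quartic threefolds the trivial rank-2 bundle specializes to a nonsplit one.
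\end{abstract}
\maketitle

Hartshorne's conjecture \cite{H} predicts that rank-2 bundles on a projective space of large dimension split. The same question can be put for smooth hypersurfaces, and there too examples become very scarce in dimension five. The indecomposable rank-2 bundles that we know of on such fivefolds fall under three headings:
\begin{enumerate}
\item In characteristic 2, Tango \cite{T} and Kumar, Peterson and Rao \cite{KPR} found bundles on $\P^5$. These can be pulled back to any fivefold.
\item The quadric $Q^5$ carries the Cayley bundles, which are homogeneous under $G_2$ \cite{O2}. Ottaviani also described related rank-3 bundles on $Q^6$ \cite{O1}.
\item Cayley bundles can be pulled back by finite maps, and more generally by graded maps of affine cones. The latter method is due to Horrocks \cite{Ho}; see also \cite{AO}.
\end{enumerate}
In the other direction, on a smooth hypersurface of dimension at least 5, a bundle of rank 2 or 3 without intermediate cohomology splits \cite{Kl,KRR,Tr}. So in characteristic zero everything in this list descends from one homogeneous bundle, and one may ask whether rank-2 bundles in dimension five are an accident of the group $G_2$. We show that they are not.

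Ran and Rathmann \cite{RR1,RR2} looked for bundles of small rank on varieties close to projective space. They found them on $\P^n\times\P^n$, by modifying a Frobenius pullback along a divisor. We also modify along a divisor, but without Frobenius. The divisor is the jumping locus of a family of bundles on $\P^1$. Our results are as follows.
\begin{enumerate}
\item (\S\ref{modif}) Suppose that the jumping divisor of a family of rank-$r$ bundles on $\P^1$ is also the determinant of a $2\times2$ matrix $\Phi$. Then the base carries a rank-$r$ sheaf that is locally free wherever the jump is minimal \emph{or} $\Phi\neq0$.
\item (\S\ref{hyp}) Let $T\subset\P^6$ be any smooth hypersurface of degree $d\geq 2$ whose section by some $\P^4$ is the determinant of a $d\times d$ Hankel matrix of linear forms. Then $T$ carries a stable rank-2 bundle with $c_1=-h$, $c_2=(d-1)h^2$. Such $T$ exist for all $d$ and in all characteristics. There is a parallel result for rank 3 in $\P^7$.
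\item (\S\ref{zero}, \S\ref{moduli}) These fivefolds contain smooth subcanonical threefolds that are not complete intersections. Over $\mathbb C$, if $3\mid d$, the bundle is not obtained from a Cayley bundle even by Horrocks' method. For $d=3$ the fivefolds depend on 32 of the 35 moduli of cubics. As far as we know, these are the first indecomposable rank-2 bundles on smooth complex cubic fivefolds.
\item (\S\ref{degen}) On a smooth quartic threefold with a double conic as a plane section, the trivial rank-2 bundle specializes to a nonsplit bundle. So the question of Koll\'ar and Peskine on limits of complete intersection curves has a negative answer on these threefolds, in every characteristic.
\end{enumerate}

We do not settle the questions on projective space that motivated this work. We obtain no rank-2 bundle on complex $\P^5$, and no answer to the Koll\'ar--Peskine question on complex $\P^3$. Our rank-2 construction also stops at dimension five (Remark \ref{limit}).

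\section*{Preliminaries}
The ground field $k$ is algebraically closed, of any characteristic unless stated otherwise. Stability means slope stability. On a hypersurface, $h$ is the hyperplane class, and Chern classes are taken in $\ell$-adic cohomology.

\subsection{Jumping divisors}
Let $T$ be a normal variety and $W$ a rank-2 bundle on $T$. Let $\pi\colon P=\operatorname{Proj}(\Sym W)\to T$, so that $\pi_*\O_P(1)=W$. Let $\cE$ be a rank-$r$ bundle on $P$ that is trivial on the generic fibre, and write $\cE(-1)=\cE\otimes\O_P(-1)$.

Locally on $T$, the cohomology of $\cE(-1)$ is computed, after any base change, by a square matrix $H$. The \emph{jumping divisor} $D$ has local equation $f=\det H$. The corank of $H$ at $t$ is $h^0(\cE_t(-1))$. Put
\[
C=R^1\pi_*\cE(-1)=\coker H,\qquad F=\pi_*\cE,\qquad T_1=\{t:\operatorname{corank}H(t)\le1\}.
\]

\begin{lem}\label{simple}
On $T_1$ the following hold.
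\begin{enumerate}
\item $F$ is locally free of rank $r$, and $R^1\pi_*\cE=0$.
\item $C$ is a line bundle on $D$, and $K:=\pi_*(\cE(-1)|_{\pi^{-1}D})=\ker(H|_D)$ is isomorphic to $C(-D)$.
\item Multiplication $\mu\colon K\otimes W\to F|_D$ is the inclusion of a subbundle.
\end{enumerate}
\end{lem}
\begin{proof}
For $t\in T_1$, the bundle $\cE_t$ is $\O^r$ or $\O(1)\oplus\O^{r-2}\oplus\O(-1)$. So $h^1(\cE_t)=0$, and (1) follows by base change. Near a point of $D\cap T_1$ we may take $H$ to be the $1\times1$ matrix $(f)$. Thus $C$ is invertible on $D$, the formation of $K$ commutes with restriction to points of $D$, and $K=\mathcal{T}or_1(C,\O_D)=C(-D)$. At such a point, $\mu$ is an isomorphism onto the sections of the summand $\O(1)$.
\end{proof}

\subsection{Hankel matrices}\label{hankel}
Let $V=\langle u,v\rangle$ and $S_n=\Sym^nV=H^0(\P^1,\O(n))$. Fix $d\ge2$ and $r\in\{2,3\}$. If $r=2$, put $m_1=d$. If $r=3$, put $m_1=\lceil d/2\rceil$ and $m_2=\lfloor d/2\rfloor$. With $B=\bigoplus_j\O(m_j)$, Serre duality gives
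\[
A:=\Ext^1(B,\O(-d))=\textstyle\bigoplus_jS_{d+m_j-2}^*.
\]
An element $a=(a^{(j)})$ of $A$ defines a rank-$r$ bundle of degree zero,
\[
0\to\O(-d)\to\cE_a\to B\to0.
\]
The cohomology of $\cE_a(-1)$ is computed by the connecting map
\[
H(a)\colon\textstyle\bigoplus_jS_{m_j-1}\to S_{d-1}^*,\qquad (p_j)\mapsto\Big(g\mapsto\sum_ja^{(j)}(p_jg)\Big).
\]
For $r=2$ this is the $d\times d$ Hankel matrix $(a_{i+j})_{0\le i,j<d}$. For $r=3$ it consists of two Hankel blocks side by side. The link between extensions on $\P^1$, Hankel matrices and secant varieties of rational normal curves is classical; see \cite{RS} for the last two.

\begin{lem}\label{codim}
The polynomial $\det H$ is nonzero. Its zero scheme in $A$ is smooth where $H$ has corank $1$. The locus of corank at least $2$ has codimension at least $r+1$.
\end{lem}
\begin{proof}
The quotient of $\End\cE_a$ by $\Hom(B,\O(-d))$ is filtered by $\O$, $\End B$ and $B(d)$, all of which have $H^1=0$. So the Kodaira--Spencer map $A\to H^1(\End\cE_a)$ is onto for every $a$. Hence a splitting type $n_1\ge\dots\ge n_r$ that occurs does so in codimension
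\[
h^1(\End\cE_a)=\textstyle\sum_{i<j}\max(n_i-n_j-1,0).
\]
In particular the general $\cE_a$ is trivial.

Corank at least 2 means $\sum_i\max(n_i,0)\ge2$. For $r=2$ the codimension is then $2n_1-1\ge3$. For $r=3$, after dualizing we may assume $n_2\le0$. Then $n_1\ge2$, and the codimension is at least $3n_1-2\ge4$.

At a point of corank 1, let $(p_j)$ and $g$ span the right and left kernels. The differential of $\det H$ is a nonzero multiple of $b\mapsto\sum_jb^{(j)}(p_jg)$. This is nonzero because some $p_jg\ne0$.
\end{proof}

\subsection{Zero sets and splitting}
\begin{lem}\label{serre}
Let $E$ be a nonsplit rank-2 bundle on a smooth hypersurface $T$ of dimension at least $3$. For $n\gg0$, the zero scheme $Y$ of a general section of $E(n)$ is smooth of codimension $2$, and is not a complete intersection of two hypersurface sections of $T$.
\end{lem}
\begin{proof}
For $n\gg0$ the sections of $E(n)$ generate its 1-jets, which gives smoothness in any characteristic (cf.\ \cite{RR2}). Write $\det E(n)=\O(c)$, and suppose that $Y$ is a complete intersection of type $(c',c'')$. Adjunction gives $c'+c''=c$. The groups $H^1$ and $H^2$ of every $\O_T(i)$ vanish, so $\Ext^1(\mathcal I_Y(c),\O_T)=H^0(\O_Y)=k$. The Koszul complexes of $E(n)$ and of $\O(c')\oplus\O(c'')$ both give nonzero classes in this group. So the two bundles are isomorphic, a contradiction.
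\end{proof}

\section{Modification along a jumping divisor}\label{modif}
We keep the notation $T,W,\cE,D,C,F,T_1$ of the Preliminaries. We describe two recipes for a locally free sheaf with the same generic fibre as $F$:
\begin{enumerate}
\item an elementary modification of $F$, available where the jump is minimal (Lemma \ref{free});
\item the restriction of $\cE$ to a section of $\pi$, available however deep the jump is (Lemma \ref{eval}).
\end{enumerate}
Theorem \ref{construction} glues them. All rank-$r$ sheaves in this section are regarded as subsheaves of the generic fibre of $F$.

\subsection{Modifying the direct image}
Work on $T_1$. For an $\O_D$-submodule $\cN\subset W|_D$, define
\[
F[\cN]=f^{-1}\{e\in F: e|_D\in\mu(K\otimes\cN)\}.
\]
This does not depend on the local equation $f$. By Lemma \ref{simple} there is an exact sequence
\begin{equation}\label{basic}
0\to F\to F[\cN]\to C\otimes\cN\to0.
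\end{equation}

\begin{lem}\label{free}
Let $\Phi\colon G\to W$ be a map of rank-2 bundles such that $\det\Phi$ has divisor $D$. Let $\cM\subset W|_D$ be the image of $\Phi|_D$. Then $F[\cM]$ is locally free on $T_1$.
\end{lem}
\begin{proof}
Near a point of $D$, trivialize $G$, $W$ and $K$. By Lemma \ref{simple}(3) we can write $F=\O^2\oplus\O^{r-2}$, so that $\mu$ identifies $K\otimes W$ with the restriction of the first summand. We may take $f=\det\Phi$. Then $f\O^2=\Phi\adj(\Phi)\O^2\subset\Phi\O^2$, and therefore
\begin{equation}\label{local}
F[\cM]=f^{-1}\Phi\,\O^2\oplus\O^{r-2}.
\end{equation}
This module is free.
\end{proof}

Note that $\cM$ is not a line bundle on $D$ at the zeros of $\Phi$. The equation $\det\Phi=f$ is what keeps the modification locally free there.

\subsection{Restricting to a section}
A nowhere vanishing local section $\ell$ of $W$ is a section of $\O_P(1)$. Its zero locus is the image of a section $\sigma_\ell$ of $\pi$. Restriction $F\to\sigma_\ell^*\cE$ is an isomorphism off $D$. It identifies $\sigma_\ell^*\cE$ with a locally free sheaf $E_\ell\supset F$.

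\begin{lem}\label{eval}
On $T_1$ we have $E_\ell=F[\O_D\,\ell]$.
\end{lem}
\begin{proof}
Push forward the sequence $0\to\cE(-1)\xrightarrow{\ell}\cE\to\sigma_{\ell*}\sigma_\ell^*\cE\to0$. This gives
\[
0\to F\to E_\ell\to C\to0,
\]
so $F\to E_\ell$ has determinant $f$, up to a unit.

Near a point of $D$, let $\kappa$ generate $K$, and lift $\mu(\kappa\otimes\ell)$ to a section $e$ of $F$. By Lemma \ref{simple}(3), $e$ is part of a frame of $F$. So $F[\O_D\ell]=F+\O f^{-1}e$ is free, and the inclusion of $F$ in it also has determinant $f$. Since $\ell$ vanishes on $\sigma_\ell$, the image of $e$ in $E_\ell$ vanishes on $D$. Thus $F[\O_D\ell]\subset E_\ell$. This inclusion has unit determinant, so it is an equality.
\end{proof}

\begin{thm}\label{construction}
Let $\Phi\colon G\to W$ and $\cM$ be as in Lemma \ref{free}. Assume that $T\setminus T_1$ has codimension at least $2$ and is disjoint from the zero scheme $\Gamma$ of $\Phi$. Then there is a rank-$r$ vector bundle $E$ on $T$ with the following properties.
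\begin{enumerate}
\item On $T_1$ there is an exact sequence $0\to F\to E\to C\otimes\cM\to0$, and $E=F[\cM]$.
\item Let $L\subset G$ be a line subbundle. On the open set where $\Phi|_L$ does not vanish, let $\sigma$ be the section of $\pi$ given by the quotient $W/\Phi(L)$. Then $E\cong\sigma^*\cE$ on this set.
\item If $r=2$, then $E|_\Gamma\cong(C\otimes G)|_\Gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
Near a point outside $\Gamma$, choose a section $g$ of $G$ such that $\ell=\Phi(g)$ does not vanish. As $\det\Phi=0$ on $D$, we have $\cM=\O_D\ell$ there. By Lemma \ref{eval}, $E_\ell=F[\cM]$ on $T_1$. So the sheaves $E_\ell$ for two choices of $g$ agree outside codimension 2. They are locally free and $T$ is normal, so they agree wherever both are defined. They glue to a bundle on $T\setminus\Gamma$, which coincides with $F[\cM]$ on $T_1\setminus\Gamma$. Since $T=T_1\cup(T\setminus\Gamma)$, Lemma \ref{free} gives a bundle $E$ on $T$. Properties (1) and (2) hold by construction and \eqref{basic}.

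For (3), use the frames of \eqref{local}. The inclusion $F\to E$ has matrix $\adj\Phi$, which vanishes on $\Gamma$. So $E|_\Gamma=(C\otimes\cM)|_\Gamma$. The surjection $G\to\cM$ now gives a surjection $(C\otimes G)|_\Gamma\to E|_\Gamma$. Both are rank-2 bundles on $\Gamma$, so it is an isomorphism.
\end{proof}

\section{Hypersurfaces with a Hankel section}\label{hyp}
Fix $d\geq2$ and $r\in\{2,3\}$, and use the notation of \S\ref{hankel}. We say that a hypersurface $T\subset\P^{r+4}$ of degree $d$ \emph{has a Hankel section} if it meets some linear subspace $\Lambda$ of codimension 2 in a hypersurface
\[
Z=\{f=0\}\subset\Lambda,\qquad f(y)=\det H(a(y)).
\]
Here $y=(y_0,\dots,y_{r+2})$ are coordinates on $\Lambda$ and $a\colon k^{r+3}\to A$ is linear. Complete the $y_i$ to coordinates on $\P^{r+4}$ by equations $x_1,x_2$ of $\Lambda$. Then $T$ has an equation
\begin{equation}\label{equation}
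x_1x_4-x_2x_3=f(y),\qquad \deg x_3=\deg x_4=d-1.
\end{equation}
We first show that $T$ can be smooth. We then construct the bundle, compute its Chern classes and prove that it is stable.

\subsection{Smoothness}
\begin{prop}\label{smooth}
For general $a$, $x_3$ and $x_4$, the hypersurface \eqref{equation} is smooth.
\end{prop}
\begin{proof}
By Lemma \ref{codim}, for general $a$ the corank is at least 2 on a subset of $\Lambda=\P^{r+2}$ of dimension at most 1. At a fixed point of $\Lambda$, the 1-jet of $a$ is arbitrary. Since $\{\det H=0\}$ is smooth in corank 1, it takes $r+3$ conditions on $a$ for $Z$ to be singular at that point with corank 1. This exceeds $\dim\Lambda$. So for general $a$ we have $\dim\Sing Z\le1$.

At a fixed point outside $\Lambda$, the 1-jet of $x_1x_4-x_2x_3$ is arbitrary as $x_3,x_4$ vary. So the general $T$ is smooth outside $\Lambda$. At a point of $Z$, the differential of the equation is $x_4\,dx_1-x_3\,dx_2-df$. It vanishes only at points of $\Sing Z$ where $x_3=x_4=0$. For general $x_3,x_4$ there are no such points.
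\end{proof}

\subsection{The bundle}
From now on $T$ is \emph{any} smooth hypersurface \eqref{equation}. Take $W=V\otimes\O_T$, so that $P=\P^1\times T$. The linear map $a$ defines an extension
\begin{equation}\label{ext}
0\to\O(-d)\boxtimes\O_T\to\cE\to B\boxtimes\O_T(-1)\to0.
\end{equation}
Its jumping divisor is $D=\{f=0\}\cap T$. Here $f\ne0$ on $T$, since otherwise $T$ would be a cone. Put $N=\bigoplus_jS_{m_j}$ and $N'=\bigoplus_jS_{m_j-1}$, of dimensions $d+r-1$ and $d$. Pushing forward \eqref{ext} and its twist gives exact sequences
\begin{gather}
0\to N'\otimes\O(-1)\xrightarrow{H}S_{d-1}^*\otimes\O\to C\to0\quad\text{on }T,\label{resC}\\
0\to F\to N\otimes\O(-1)\to S_{d-2}^*\otimes\O\to0\quad\text{on }T_1.\label{resF}
\end{gather}
Let $G=\O(-1)\oplus\O(1-d)$, and let $\Phi\colon G\to W$ have columns
\[
\ell_1=x_1u+x_2v,\qquad \ell_2=x_3u+x_4v.
\]
Equation \eqref{equation} says that $\det\Phi=f$ on $T$. Write $R=T\setminus T_1$.

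\begin{lem}\label{loci}
We have $R\cap\Gamma=\emptyset$ and $R\cap\Lambda\neq\emptyset$. The scheme $Z$ is integral. Both $R$ and $\Gamma$ have codimension at least $3$ in $T$.
\end{lem}
\begin{proof}
At a point of $R\cap\Gamma$ both sides of \eqref{equation} vanish to order at least 2, so $T$ would be singular.

Thus $x_1,\dots,x_4$ have no common zero on $R$. They define a finite morphism from $R$ to the surface $x_1x_4=x_2x_3$ in $\P(1,1,d-1,d-1)$. So $\dim R\le2$, while $\dim T\geq5$.

Square matrices of corank at least 2 form a cone of codimension 4, and $\dim\Lambda\geq4$. So $R\cap\Lambda\ne\emptyset$.

As in the proof of Proposition \ref{smooth}, $x_3$ and $x_4$ have no common zero on $\Sing Z$. So $\dim\Sing Z\le1$, and the hypersurface $Z$ is normal and integral. Finally $\Gamma\subset Z$ misses $R\cap\Lambda$, so it is a proper closed subset of $Z$.
\end{proof}

Theorem \ref{construction} now gives a rank-$r$ bundle $E$ on $T$. Since $R$ has codimension at least 3, for all $i$ we have
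\begin{equation}\label{depth}
H^0(T_1,\O(i))=H^0(T,\O(i)),\qquad H^1(T_1,\O(i))=0.
\end{equation}

\begin{prop}\label{chern}
$c_1(E)=(1-r)h$ and $c_2(E)=(d+r-3)h^2$.
\end{prop}
\begin{proof}
By the Lefschetz theorem, $H^2(T)$ and $H^4(T)$ are generated by $h$ and $h^2$. So it is enough to compute degrees on a general linear section of dimension 2. By Lemma \ref{loci} this surface misses $R$ and $\Gamma$. On it, $C$ and $\cM$ are line bundles on the curve $D$. By Riemann--Roch, numerically
\[
[C\otimes\cM]=[C]+[\cM]-[\O_D],\qquad\text{and}\qquad[\cM]=2[\O_D]-[\coker\Phi].
\]
Theorem \ref{construction}(1), \eqref{resC} and \eqref{resF} give, modulo $h^3$,
\begin{align*}
\ch E&=\big((d+r-1)e^{-h}-(d-1)\big)+d(1-e^{-h})\\
&\qquad+(1-e^{-dh})-\big(2-e^{-h}-e^{(1-d)h}\big)\\
&=re^{-h}+e^{(1-d)h}-e^{-dh}.
\end{align*}
So $c_1=(1-r)h$ and $\ch_2=\frac12(r+1-2d)h^2$. Hence $c_2=\big(d+\frac12r(r-3)\big)h^2$, which is the stated value for $r=2,3$.
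\end{proof}

\subsection{Stability}
\begin{prop}\label{vanish}
$H^0(E)=0$ and $\Hom(E,\O(-1))=0$.
\end{prop}
\begin{proof}
By \eqref{resF} and \eqref{depth}, $F$ has no sections on $T_1$. So a section of $E$ is determined by its image $c$ in
\[
H^0(T_1,C\otimes\cM)\subset H^0(T_1,C\otimes W)=S_{d-1}^*\otimes V.
\]
The last equality follows from \eqref{resC} and \eqref{depth}. Write $c=c_1u+c_2v$. Every local section of $\cM$ has zero wedge product with $\ell_1$. So $x_2c_1-x_1c_2=0$ in $H^0(T_1,C(1))$. By \eqref{resC} and \eqref{depth} again,
\[
x_2c_1-x_1c_2=Hb\qquad\text{for some }b\in N'.
\]
This is an identity of linear forms, and the right side involves only the $y_i$. So $c_1=c_2=0$, and $H^0(E)=0$.

Now let $\psi\colon E\to\O(-1)$. By \eqref{resF} and \eqref{depth}, $\psi|_F$ is induced by a constant functional $\varphi\in N^*$. Let $\kappa$ be a column of $\adj H$. It is a vector in $N'$ whose entries are forms of degree $d-1$ in $y$, and on $D$ it takes values in $K$. Put $p=\varphi(u\kappa)$ and $q=\varphi(v\kappa)$.

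If $e$ is a local lift of $\mu(\kappa\otimes\ell_1)$ to $F$, then $f^{-1}e\in E$. So $\psi(e)$ vanishes on $D$. This says that $(x_1p+x_2q)/f$ is a regular function on $T_1$, hence a constant $\alpha$. So there is a constant $\beta$ and an identity of forms of degree $d$,
\[
x_1p+x_2q=\alpha f+\beta(x_1x_4-x_2x_3-f).
\]
Setting $x_1=x_2=0$ gives $\alpha=\beta$. The terms of degree one in $x_1,x_2$ then give
\[
p=\beta\,x_4|_\Lambda,\qquad q=-\beta\,x_3|_\Lambda.
\]
Evaluate at a point of $R\cap\Lambda$. There $\adj H=0$, so $p=q=0$, whereas $(x_3,x_4)\ne(0,0)$ by Lemma \ref{loci}. So $\beta=0$, and $p=q=0$ identically.

This holds for every column of $\adj H$, which is generically invertible. Hence $\varphi$ kills $uN'+vN'=N$, and $\psi=0$.
\end{proof}

We can now collect the results of this section.

\begin{thm}\label{main}
Let $d\ge2$, and let $k$ have any characteristic.
\begin{enumerate}
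\item Every smooth hypersurface of degree $d$ in $\P^6$ with a Hankel section carries a stable rank-2 vector bundle with $c_1=-h$ and $c_2=(d-1)h^2$.
\item Every smooth hypersurface of degree $d$ in $\P^7$ with a Hankel section (with two blocks) carries a stable rank-3 vector bundle with $c_1=-2h$ and $c_2=dh^2$.
\end{enumerate}
Smooth hypersurfaces of both kinds exist for every $d$.
\end{thm}
\begin{proof}
Existence is Proposition \ref{smooth}, and the Chern classes are given by Proposition \ref{chern}. The slope of $E$ is $-1/2$ or $-2/3$, and $\operatorname{Pic}T=\mathbb Zh$. A destabilizing subsheaf of rank 1 would give a nonzero map $\O\to E$. If $r=3$, a destabilizing subsheaf of rank 2 has $c_1\ge-h$, so its quotient would give a nonzero map $E\to\O(-1)$. Proposition \ref{vanish} excludes both.
\end{proof}

\begin{rem}\label{limit}
The dimension cannot be raised by this method. For $r=2$, the locus where $\Phi=0$ and $H$ has corank at least 2 has codimension at most $4+3$. So it is nonempty in $\P^7$. There the hypersurface \eqref{equation} is singular and the hypothesis of Theorem \ref{construction} fails. For $r=3$ the same happens in $\P^8$.
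\end{rem}

\section{Geometry of zero sets}\label{zero}
In this section and the next, $r=2$. The Hankel threefold $Z$ can be recovered from a section of a twist of $E$.

\begin{prop}
The bundle $E(d)$ has a section whose zero scheme is a locally complete intersection structure of multiplicity $d^2-1$ on $Z$. Its dualizing sheaf is $\O(3d-8)$.
\end{prop}
\begin{proof}
On $T\setminus Z$ the column $\ell_1$ does not vanish, and $W/\ell_1\O(-1)\cong\O(1)$. By Theorem \ref{construction}(2) and \eqref{ext}, there is an exact sequence of bundles on $T\setminus Z$,
\[
0\to\O(-d)\to E\to\O(d-1)\to0.
\]
The first map extends to a section of $E(d)$ on $T$ that vanishes only within $Z$. Now $c_2(E(d))=(d^2-1)h^2\neq0$, and $Z$ is integral of class $h^2$. So the zero scheme is supported on all of $Z$, with multiplicity $d^2-1$. Adjunction gives the last claim, since $\omega_T=\O(d-7)$ and $\det E(d)=\O(2d-1)$.
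\end{proof}

A stable bundle does not split, so Lemma \ref{serre} gives the following.

\begin{cor}
Every smooth hypersurface $T\subset\P^6$ with a Hankel section contains infinitely many families of smooth subcanonical threefolds that are not complete intersections in $T$.\qed
\end{cor}

\section{Cayley bundles and moduli of cubics}\label{moduli}
Here $k=\mathbb C$. For $d=2$, our bundle is stable on $Q^5$ with $c_1=-h$ and $c_2=h^2$, so it is a Cayley bundle \cite{O2}. We check that the construction goes beyond the pullbacks of this bundle, and then count the cubics to which it applies.

\subsection{Weighted pullbacks}
The pullback of a Cayley bundle to the punctured cone
\[
\widetilde Q=\{z_0^2=z_1z_1'+z_2z_2'+z_3z_3'\}\setminus\{0\}
\]
is equivariant under $G_2\times\mathbb G_m$. Let $w_1,w_2,w_3,e$ be integers with $\sum w_i=0$. Suppose that $z_0,z_i,z_i'$ are forms of degrees $e$, $e+w_i$, $e-w_i$, which satisfy the quadratic relation on $T$ and have no common zero there. They give an equivariant map from the punctured cone over $T$ to $\widetilde Q$, and hence a rank-2 bundle on $T$. This is the method of \cite{Ho}. We call the twists of such bundles \emph{weighted pullbacks}. Ordinary pullbacks are the case $w_i=0$.

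\begin{prop}
If $3\mid d$, then $E$ is not a weighted pullback of a Cayley bundle.
\end{prop}
\begin{proof}
The discriminant $c_1^2-4c_2$ is unchanged by twisting. The space $\widetilde Q$ is a rational homology 11-sphere, so its rational equivariant cohomology in degree 4 is that of a point. The discriminant of a weighted pullback is therefore $(\lambda\sum w_i^2+\nu e^2)h^2$, for universal constants $\lambda,\nu$.

The case $w=0$ gives $\nu=-3$. The cocharacter with $e=0$ and $w=(0,1,-1)$ is the coroot of a long root. It fixes an extremal weight vector in $\widetilde Q$, and acts on the fibre there with weights $\pm1$. So $\lambda=2$. The coefficient of $h^2$ is thus
\[
4(w_1^2+w_1w_2+w_2^2)-3e^2\equiv(w_1-w_2)^2\pmod3.
\]
For $E$ the coefficient is $5-4d\equiv2\pmod 3$, which is not a square.
\end{proof}

\subsection{Cubic fivefolds}
For $d=3$ and general $a$, the threefold $Z$ is the \emph{chordal cubic} $\{J=0\}\subset\P^4$, where $J$ is the generic $3\times3$ Hankel determinant. It is the secant variety of a rational normal quartic $X$, and $X$ is its singular locus.

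\begin{thm}
The smooth cubic fivefolds that have the chordal cubic as a linear section form an irreducible family of codimension $3$ in the space of all cubics. Each of them carries a stable rank-2 bundle with $c_1=-h$ and $c_2=2h^2$.
\end{thm}
\begin{proof}
The second statement is Theorem \ref{main}. The stabilizer of $J$ in $GL_5$ preserves $X$, so it lies in the image of $GL_2$. That group acts on $J$ by a nontrivial character. So the stabilizer has dimension 3, and the orbit of $J$ has dimension 22.

Consider pairs consisting of a cubic form on $\P^6$ and a subspace $\Lambda\cong\P^4$, such that the restriction of the form to $\Lambda$ lies in this orbit. They form an irreducible variety of dimension
\[
10+22+(84-35)=81,
\]
while cubic forms have dimension 84. By Proposition \ref{smooth} the cubic in a general pair is smooth. It remains to show that the projection to cubic forms is unramified at every pair with a smooth cubic.

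Write the cubic as in \eqref{equation}, with $f=J$. A first-order deformation $x_i=\epsilon\lambda_i(y)$ of $\Lambda$ changes the restricted form by $\epsilon(\lambda_1x_4-\lambda_2x_3)|_\Lambda$. The tangent space to the orbit is spanned by the forms $y_i\,\partial J/\partial y_j$, which vanish on $X$. So a tangent vector to the fibre satisfies $\lambda_1x_4=\lambda_2x_3$ on $X\cong\P^1$. On this curve $x_3,x_4$ have degree 8 and no common zero, because the cubic is smooth. The $\lambda_i$ have degree 4, so they vanish on $X$. Since $X$ spans $\Lambda$, they are zero.
\end{proof}

\section{A degeneration of the trivial bundle}\label{degen}
The characteristic is again arbitrary. Koll\'ar and Peskine asked whether a smooth limit of complete intersection curves in complex $\P^3$ is a complete intersection. Equivalently, must a limit of split rank-2 bundles split? See \cite{SK}, where the question is related to maps into the affine Grassmannian. In positive characteristic the answer is no, by N.~Mohan Kumar \cite{MK}. We obtain a degeneration on certain quartic threefolds, in all characteristics, by letting one entry of $\Phi$ be the parameter.

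Let $T\subset\P^4$ be a smooth quartic that meets the plane $x=y=0$ in a double conic. Its equation is
\[
xc+yc'-q^2=0,\qquad\deg q=2,\quad\deg c=\deg c'=3.
\]
General $q,c,c'$ give a smooth quartic, by the argument of Proposition \ref{smooth}. Smoothness implies that $x,y,q,c,c'$ have no common zero.

\begin{thm}
There is a rank-2 bundle $E$ on $T\times\A^1$ that is trivial over $T\times(\A^1\setminus\{0\})$ and whose restriction $E_0$ to $T\times\{0\}$ does not split.
\end{thm}
\begin{proof}
Work on $T\times\A^1$, with coordinate $t$ on $\A^1$. Take $W=\O\oplus\O(1)$. Since
\[
R^1\pi_*\O_P(-4)\otimes\O(4)=\O(3)\oplus\O(2)\oplus\O(1),
\]
the triple $(c',q,y)$ defines an extension
\[
0\to\O_P(-2)\to\cE\to\O_P(2)\otimes\pi^*\O(-4)\to0.
\]
Its matrix $H$, and the map $\Phi\colon\O\oplus\O(-3)\to W$ that we use, are
\[
H=\begin{pmatrix}c'&q\\q&y\end{pmatrix},\qquad
\Phi=\begin{pmatrix}t&c\\x&0\end{pmatrix}.
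\]
The equation of $T$ says that $\det H=\det\Phi$, and this form is nonzero on $T$. On the locus $\{y=q=c'=0\}\subset T$, the forms $x$ and $c$ have product zero and no common zero. So this locus is finite, and $\Phi\neq0$ over it. Theorem \ref{construction} therefore gives a rank-2 bundle $E'$. Put $E=E'(2)$.

For $t\ne0$ the first column of $\Phi$ does not vanish, and the quotient of $W$ by it is $\O(1)$. By Theorem \ref{construction}(2), $E'$ is there an extension of $\O(-2)$ by $\O(-2)$. Since $H^1(\O_T)=0$, the bundle $E$ is trivial for $t\neq0$.

The zero scheme of $\Phi$ is $\Gamma=\{x=c=\det H=0\}\subset\P^4\times\{0\}$. The forms $y,q,c'$ map $\Gamma$ finitely to the curve $yc'=q^2$ in $\P(1,2,3)$. So $\Gamma$ is a complete intersection curve. By Theorem \ref{construction}(3),
\[
E_0|_\Gamma\cong C|_\Gamma(2)\oplus C|_\Gamma(-1).
\]
Suppose that $E_0$ splits. The Krull--Schmidt theorem \cite{At} then gives $C|_\Gamma\cong\O_\Gamma(i)$ for some $i$, so the graded module $\bigoplus_nH^0(C|_\Gamma(n))$ is cyclic.

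On the other hand, let $\mathsf B$ be the quotient of the homogeneous coordinate ring of $\P^4$ by $(x,c)$. It is Cohen--Macaulay of dimension 3, and $\det H$ is a nonzerodivisor in it. So $\coker(H\otimes\mathsf B)$ has depth 2, and hence equals $\bigoplus_nH^0(C|_\Gamma(n))$. The entries of $H$ have positive degree, so this module needs two generators. This is a contradiction.
\end{proof}

\begin{cor}
On $T$ there is a smooth family of curves whose general member is a complete intersection in $T$ and whose special member is not. If $k=\mathbb C$, there is a nonconstant morphism from $T$ to the affine Grassmannian of $SL_2$.
\end{cor}
\begin{proof}
For $n\gg0$, choose a section of $E_0(n)$ as in Lemma \ref{serre}, and lift it to $E(n)$ by Serre vanishing. Its zero scheme is smooth over a neighbourhood of $0\in\A^1$. The fibres for $t\ne0$ are complete intersections of type $(n,n)$ in $T$, and the fibre at $t=0$ is not a complete intersection.

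By \cite[Theorem 2.5]{SK}, an irreducible complex projective variety has a nonconstant morphism to the affine Grassmannian of $SL_2$ if it carries a nontrivial rank-2 family over the formal disc, with trivial determinant, that is trivial over the punctured disc. The bundle $E$ provides such a family.
\end{proof}

\end{document}
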